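\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\numberwithin{theorem}{section}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{problem}[theorem]{Problem}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\CP}{{\mathbb{CP}}}
\newcommand{\E}{{\mathcal E}}
\newcommand{\lk}{\operatorname{lk}}

\begin{document}
\title{Knotted symplectic spheres in rational $4$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that homologous symplectic spheres in a rational $4$-manifold need not be embedded in the same way, and we find exactly where uniqueness first fails. For a fixed K\"ahler form on $\CP^2\#10\overline{\CP^2}$, a single homology class contains infinitely many symplectic $(-4)$-spheres that are topologically isotopic but pairwise smoothly inequivalent. The same class contains infinitely many whose complements have distinct fundamental groups. Both numbers are optimal: homologous symplectic spheres in a rational $4$-manifold are smoothly equivalent if their self-intersection is at least $-3$, or if $b_2^-\leq 9$. The exotic spheres are detected by a cyclic branched cover, and optimality is proved by a reversible sequence of symplectic blow-downs.
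\end{abstract}

\section{Introduction and the main results}

The subject of this paper is the genus zero case of the symplectic isotopy problem in rational $4$-manifolds: is an embedded symplectic sphere determined by its homology class? We call two spheres {\it equivalent} if an ambient diffeomorphism carries one onto the other, preserving all orientations. Isotopic spheres are equivalent.

In positive genus the answer is known to be negative. Fintushel and Stern \cite{FS2} found infinitely many homologous, inequivalent symplectic tori in the rational elliptic surface (see also \cite{Sm,EP}). Park, Poddar and Vidussi \cite{PPV} found non-isotopic families of higher genus in other manifolds. For spheres the evidence has pointed the other way. By the theory of Gromov and McDuff, homologous symplectic spheres of square at least $-1$ are symplectically isotopic (cf. \cite{LiW}, Proposition 3.2). In rational manifolds, uniqueness up to equivalence was extended to $(-2)$-spheres and certain $(-4)$-spheres in \cite{LiW,BLW}, and the classes of symplectic $(-4)$-spheres were listed by Dorfmeister, Li and Wu \cite{DLW}. The closest negative result is due to Hayden \cite{H}, who constructed exotic pairs of symplectic spheres in certain convex symplectic $4$-manifolds. To our knowledge the rational case has remained open.

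Write $X_N=\CP^2\#N\overline{\CP^2}$. For a symplectic form on $X_N$ with canonical class $K$, let $\E$ be the set of classes of symplectic $(-1)$-spheres. A {\it standard basis} of $H_2(X_N)$ is an orthogonal basis $H,E_1,\dots,E_N$ with $H^2=1$, $E_i\in\E$ and $K=-3H+\sum_i E_i$. For $N\geq 10$ and $n\geq 2$, set
$$
F=3H-E_1-\cdots-E_9,\qquad A_n=nF-2E_{10}.
$$
The classes $A_n$ have square $-4$, and they appear in the list of \cite{DLW}. Our main results are the following.

\begin{theorem}\label{t:group}
For each $N\geq 10$ there is a K\"ahler form $\omega$ on $X_N$ with the following property. For every $n\geq 4$, the class $A_n$ contains infinitely many $\omega$-symplectic spheres whose complements have pairwise non-isomorphic fundamental groups. For $n=4$ these groups are $(\Z_m\oplus\Z_m)\rtimes\Z_2$ with $m$ odd, and for $n\geq 5$ they are infinite and word-hyperbolic.
\end{theorem}

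\begin{theorem}\label{t:exotic}
For the same $(X_N,\omega)$ and every even $n\geq 4$, the class $A_n$ contains $\omega$-symplectic spheres $S_1,S_2,S_3,\dots$ such that
\begin{itemize}
\item[(1)] $\pi_1(X_N\setminus S_p)=\Z_2$ for all $p$;
\item[(2)] any two of them are topologically ambient isotopic;
\item[(3)] no diffeomorphism of $X_N$ carries $S_p$ onto $S_{p'}$ for $p\neq p'$.
\end{itemize}
\end{theorem}

Neither the number $10$ nor the self-intersection $-4$ can be improved.

\begin{theorem}\label{t:sharp}
Let $S,S'$ be homologous symplectic spheres in a symplectic rational $4$-manifold $X$. Then $S$ and $S'$ are equivalent in each of the following cases:
\begin{itemize}
\item[(1)] $b_2^-(X)\leq 9$;
\item[(2)] $S^2\geq -3$;
\item[(3)] $S^2=-4$, and $[S]\neq A_n$ for every standard basis and every $n\geq 2$.
\end{itemize}
\end{theorem}

Blowing our spheres up or down gives two further families.

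\begin{corollary}\label{c:more}
{\em(1)} For all $k\geq 4$ and $N\geq k+6$, some K\"ahler form on $X_N$ admits infinitely many homologous symplectic $(-k)$-spheres, no two of which are symplectically isotopic.

{\em(2)} For each $n\geq 4$, there are infinitely many irreducible rational symplectic curves $\Gamma\subset\CP^2$ of degree $3n$, each with nine ordinary $n$-fold points, one node and no other singularities, such that the pairs $(\CP^2,\Gamma)$ are pairwise non-homeomorphic.
\end{corollary}

Our blowing-down argument follows Chen \cite{C1}. He studies symplectic surfaces in a rational $4$-manifold from two sides: by a cyclic cover of the orbifold that they define, and by a reversible sequence of blow-downs. His orbifolds have vanishing canonical class. If we give a sphere in the class $A_n$ isotropy of order $2$, the resulting orbifold has canonical class $(\frac n2-1)F$ when $N=10$. So $n=2$ is the case of \cite{C1}, where the double cover is Calabi--Yau. For even $n\geq 4$ the cover is no longer Calabi--Yau, and its Seiberg--Witten invariants detect the knotting of the sphere. The blow-downs give Theorem \ref{t:sharp}, whose algebraic model is the theory of Coolidge and Kumar--Murthy \cite{KM}.

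The spheres are made by the braiding operation of \cite{FS2}, which is also the source of the link surgery description of the double cover. Fundamental groups were used to distinguish braided tori in \cite{Sm}. The new point in the construction is that one strand may be a {\it nodal} fibre. Blowing up the node lowers the genus to zero, and the knotting survives.

Among spheres of square at least $-4$, our theorems leave two types of classes undecided.

\begin{problem}
Are homologous symplectic spheres in the class $A_2$, or in the class $A_3$, always equivalent?
\end{problem}

The paper is organized as follows. In Section 2 we construct the spheres, prove Theorems \ref{t:group} and \ref{t:exotic}, and record the smallest examples. Section 3 contains the blowing-down argument and the proofs of Theorem \ref{t:sharp} and Corollary \ref{c:more}.

\section{Proof of the main theorems}

\subsection{The construction}
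Let $Y$ be the blow-up of $\CP^2$ at the base points of a generic pencil of cubics. It carries an elliptic fibration $f:Y\to\CP^1$ with fibre class $F$, twelve nodal fibres, and sections $E_1,\dots,E_9$. Choose a local coordinate $z$ on the base centred at a critical value, and write $F_z=f^{-1}(z)$. After rescaling $z$, there are holomorphic coordinates $(u,v)$ centred at the node of $F_0$ in which $f=uv$. We may assume that they cover the bidisc $|u|,|v|\leq 2$, and that this bidisc misses the nine sections. For a small closed disc $D=\{|z|\leq\rho\}$, put
$$
U=\{|u|\leq 1,\ |v|\leq 1,\ uv\in D\},\qquad P=\{1\leq|u|\leq 2,\ uv\in D\}.
$$
The coordinates $(u,z)$ identify $P$ with the product of an annulus and $D$. The closure of $f^{-1}(D)\setminus U$ is an annulus bundle over $D$. We fix a trivialization $S^1\times I\times D$ of it that extends the one on $P$.

Let $Z$ be the closure of $Y\setminus f^{-1}(D)$. Then $Z$ is simply connected. Indeed, $\pi_1(Z)$ is the quotient of $H_1(T^2)$ by eleven of the vanishing cycles. The corresponding eleven Dehn twists act trivially on this quotient. They generate the whole monodromy group $SL(2,\Z)$, because the product of all twelve twists is trivial, and $SL(2,\Z)$ has no nonzero coinvariants. In the same way, the complement of a regular fibre is simply connected.

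We realize $X_N$ by blowing up $Y$ at the node of $F_0$, with exceptional curve $E_{10}$, and at $N-10$ interior points of $Z$. Let $\omega$ be any K\"ahler form on this surface. The blow-ups do not touch $P$, and the annuli $\{z=\text{const}\}$ in $P$ are complex. By compactness there is a constant $c>0$ such that every graph $z=g(u)$ in $P$ with $|dg|\leq c$ is $\omega$-symplectic.

Given $n$, fix real points $0=z_1<z_2<\cdots<z_n<\min(\rho,c/4)$. We regard the braid group $B_n$ as the mapping class group of $(D,\{z_j\})$, with standard generators $\sigma_1,\dots,\sigma_{n-1}$. A braid $\beta$ is traced out by smooth paths $\gamma_1,\dots,\gamma_n:[1,2]\to D$ that are distinct at each time, are constant near the endpoints, and begin and end in $\{z_j\}$.

Whatever $\beta$ is, we can arrange that $|\gamma_j'|\leq c$. During the first third of the interval, scale the points $z_j$ down by a factor $\epsilon$; this can be done at speed at most $4z_n$. During the second third, perform the braid at scale $\epsilon$, with $\epsilon$ so small that the speed is at most $c$. During the last third, scale back up. Now define
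$$
\hat S_\beta=\Big(\bigcup_{j}F_{z_j}\setminus P\Big)\cup\bigcup_j\{(u,z)\in P: z=\gamma_j(|u|)\}\subset Y,
$$
and let $S_\beta\subset X_N$ be its proper transform. {\it From now on we assume that the closure $\hat\beta$ is a knot.}

\begin{lemma}\label{l:sphere}
$S_\beta$ is an embedded $\omega$-symplectic sphere in the class $A_n$.
\end{lemma}

\begin{proof}
The surface is complex outside $P$ and symplectic in $P$ by the choice of $c$. The proper transform $C$ of $F_0$ is a sphere in the class $F-2E_{10}$, and $C\setminus P$ consists of two discs. For $j>1$, $F_{z_j}\setminus P$ is an annulus. Since $\beta$ permutes the strands cyclically, the $n$ graphs join these pieces in a single chain with a disc at each end. Hence $S_\beta$ is a sphere. It differs from $C\cup F_{z_2}\cup\cdots\cup F_{z_n}$ by a cycle in $P$, and $H_2(P)=0$.
\end{proof}

\subsection{The fundamental group}
Let $D^\circ=D\setminus\{z_j\}$, with a base point on $\partial D$. Let $x_1,\dots,x_n$ be the standard free generators of $\pi_1(D^\circ)$, so that $x_1\cdots x_n=[\partial D]$. The generator $\sigma_i$ sends $x_i$ to $x_ix_{i+1}x_i^{-1}$, sends $x_{i+1}$ to $x_i$, and fixes the other $x_j$.

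\begin{lemma}\label{l:pi1}
We have $\pi_1(Y\setminus\hat S_\beta)=\langle x_1,\dots,x_n\mid x_1\cdots x_n=1,\ \beta(x_i)=x_i\rangle$, where the $x_i$ are meridians. The group $G_\beta:=\pi_1(X_N\setminus S_\beta)$ is obtained by adding the relations $x_i^2=1$.
\end{lemma}

\begin{proof}
The space $f^{-1}(D)\setminus\hat S_\beta$ is a union of two pieces. The first is $U\setminus\hat S_\beta$, an annulus bundle over $D^\circ$. The second is the product of $S^1$ with the complement of the braid in $I\times D$. They meet along two copies of $S^1\times D^\circ$, each of which is a deformation retract of either piece.

Let $\delta$ be the class of the circle factor. Modulo $\delta$, the map $f$ identifies the fundamental groups of the first piece and of both of its ends with $\pi_1(D^\circ)$. Passing through the second piece acts on this group by $\beta^{\pm1}$. Hence
$$
\pi_1(f^{-1}(D)\setminus\hat S_\beta)/\langle\!\langle\delta\rangle\!\rangle=\langle x_1,\dots,x_n,t\mid tx_it^{-1}=\beta(x_i)\rangle,
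$$
where $t$ is a loop dual to $\delta$ in the fibre over the base point. The group $\pi_1(f^{-1}(\partial D))$ is generated by $\delta$, $t$ and a lift of $x_1\cdots x_n$. Attaching the simply connected manifold $Z$ kills exactly these elements. This proves the first claim.

The blow-ups in $Z$ do not change the group. Adding $E_{10}\setminus S_\beta$ kills the meridian of $E_{10}$, which is the loop $u=v=\epsilon e^{i\theta}$ in $U$. Its image under $f$ winds twice around $0$, so it is conjugate to $x_1^2$. Finally, the $x_i$ are all conjugate, because $\hat\beta$ is a knot.
\end{proof}

\noindent{\bf Proof of Theorem \ref{t:group}:}

\vspace{2mm}

Take $\beta=\sigma_1^m\sigma_2^m\cdots\sigma_{n-1}^m$ with $m$ odd, and put
$$
\Delta_n=\langle x_1,\dots,x_n\mid x_i^2=1,\ x_1\cdots x_n=1\rangle.
$$
We claim that
\begin{equation}\label{e:pres}
G_\beta=\Delta_n/\langle\!\langle (x_ix_{i+1})^m,\ 1\leq i\leq n-1\rangle\!\rangle.
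\end{equation}
When the $x_j$ are involutions, $\sigma_i^m$ multiplies both $x_i$ and $x_{i+1}$ on the left by $(x_ix_{i+1})^m$. So the relations in (\ref{e:pres}) imply those of Lemma \ref{l:pi1}. Conversely, let $q:\Delta_n\to G_\beta$ be the quotient map, and write $\beta=\sigma_1^m\circ\beta'$. Since $\beta'$ fixes $x_1$, the equation $q\circ\beta=q$ gives $q(x_1x_2)^m=1$. Then $q\circ\sigma_1^m=q$, so $q\circ\beta'=q$, and we continue by induction.

For $n=4$, we have $\Delta_4=\Z^2\rtimes\Z_2$. The elements $x_1x_2$ and $x_2x_3$ form a basis of $\Z^2$, and $x_3x_4=(x_1x_2)^{-1}$. Thus $G_\beta=(\Z_m\oplus\Z_m)\rtimes\Z_2$.

For $n\geq 5$, $\Delta_n$ is the orientation-preserving subgroup of the reflection group of a right-angled hyperbolic $n$-gon, and the $x_i$ are the rotations about the vertices. The infinite dihedral groups $H_i=\langle x_i,x_{i+1}\rangle$, with indices modulo $n$, are the stabilizers of the geodesics containing the $n$ sides. These geodesics lie in distinct orbits. So the $H_i$ form an almost malnormal family of quasiconvex subgroups, and $\Delta_n$ is hyperbolic relative to them (\cite{Bow}, Theorem 7.11).

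We apply Osin's filling theorem (\cite{O}, Theorem 1.1). It provides a finite set of nontrivial elements with the following property. If normal subgroups $N_i\subset H_i$ avoid this set, then the groups $H_i/N_i$ inject into $\Delta_n/\langle\!\langle\bigcup N_i\rangle\!\rangle$, and this quotient is hyperbolic relative to them. Take $N_i=\langle(x_ix_{i+1})^m\rangle$ for $i<n$ and $N_n=1$, with $m$ large. Then $G_\beta$ is hyperbolic relative to virtually cyclic groups, so it is word-hyperbolic. It contains $H_n$, so it is infinite, and it contains an element of order $m$. In a word-hyperbolic group the orders of torsion elements are bounded. Therefore infinitely many isomorphism types occur as $m\to\infty$. \qed

\subsection{The double cover}
For the rest of this section $n\geq 4$ is even. Then $A_n$ is divisible by $2$, and there is a unique double cover $\tilde X_\beta\to X_N$ branched along $S_\beta$.

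Suppose that $\hat\beta$ is the unknot. The double cover of $S^3$ branched along $\hat\beta$ is $S^3$, and the braid axis lifts to a link $L_\beta=K_1\cup K_2$. This link is fibred. Its fibre $\Sigma$ is the double cover of $D$ branched at $n$ points, and its monodromy is the lift of $\beta$ that fixes $\partial\Sigma$ pointwise.

Recall the link surgery manifold $Y_L$ of a two-component link $L$ (\cite{FS1}, Section 3). It is obtained by gluing two copies of $Y\setminus\nu(F)$ to $S^1\times(S^3\setminus\nu(L))$, so that the meridians of $F$ go to the boundary circles of a Seifert surface. It is simply connected, has $b_2^+=3$, and is of simple type. Fintushel and Stern prove that its Seiberg--Witten polynomial is the symmetrized two-variable Alexander polynomial of $L$.

\begin{lemma}\label{l:cover}
If $\hat\beta$ is the unknot, then $\tilde X_\beta$ is diffeomorphic to $Y_{L_\beta}\#(2N-20)\overline{\CP^2}$.
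\end{lemma}

\begin{proof}
Each blow-up in $Z$ lifts to two blow-ups, so we may assume $N=10$. Moving $z_1$ from $0$ to a small $\epsilon>0$ turns $\hat S_\beta$ into an embedded torus $T_\beta\subset Y$. Outside a small ball $B$ about the node this is an isotopy. Inside $B$ it replaces $\{uv=0\}$ by $\{uv=\epsilon\}$.

The double cover of $B$ branched along $\{uv=\epsilon\}$ is the Milnor fibre of $w^2=uv$. The double cover of the blown-up ball, branched along the proper transform of $\{uv=0\}$, is the minimal resolution of the same singularity. Both are the disc bundle over $S^2$ with Euler number $-2$. Every orientation-preserving diffeomorphism of its boundary $\mathbb{RP}^3$ is isotopic to the identity \cite{Bon}. Hence $\tilde X_\beta$ is diffeomorphic to the double cover of $Y$ branched along $T_\beta$.

Choose a disc $D'\subset D\setminus\{0\}$ containing the segment $[\epsilon,z_n]$, and isotope the braid, relative to its endpoints, into $I\times D'$. The fibration is trivial over $D'$, so
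$$
(f^{-1}(D'),T_\beta)=S^1\times(S^1\times D',\hat\beta).
$$
The complement of $f^{-1}(D')$ is simply connected, so it lifts to two copies of $Y\setminus\nu(F)$. In particular the cover is trivial over $f^{-1}(\partial D')$. View $S^1\times D'$ as the exterior of the braid axis in $S^3$. Over $f^{-1}(D')$ the cover is then given by the linking number with $\hat\beta$ modulo $2$, so it is $S^1\times(S^3\setminus\nu(L_\beta))$. The meridian $\partial D'$ of $F$ lifts to the two components of $\partial\Sigma$. This is the gluing that defines $Y_{L_\beta}$.
\end{proof}

We use the following braids, which are of the same kind as those in \cite{FS2}:
$$
\beta_p=\sigma_1\sigma_2^{\,p}\sigma_3\sigma_2^{\,1-p}\sigma_4\cdots\sigma_{n-1},\qquad p\geq 1.
$$
Markov destabilization removes $\sigma_{n-1},\dots,\sigma_3$ in turn and leaves $\sigma_1\sigma_2$. So each $\hat\beta_p$ is the unknot.

\begin{lemma}\label{l:link}
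The components of $L_{\beta_p}$ satisfy $|\lk(K_1,K_2)|=\frac n2+p(p-1)$.
\end{lemma}

\begin{proof}
Let $\phi$ be the monodromy. Suppose that $\xi\in H_1(\Sigma,\partial\Sigma)$ has variation $\phi(\xi)-\xi=\pm[K_1]\in H_1(\Sigma)$, and let $l=\langle\xi,K_1\rangle$ be the intersection number. Sweeping $\xi$ around the mapping torus shows that the push-off of $K_1$ into $\Sigma$ is homologous in the link exterior to $\pm l(\mu_1-\mu_2)$, where $\mu_i$ is the meridian of $K_i$. Comparing coefficients of $\mu_2$ gives $|\lk(K_1,K_2)|=|l|$.

The generator $\sigma_i$ lifts to the Dehn twist along a curve $a_i$, and $a_1,\dots,a_{n-1}$ is a chain that forms a basis of $H_1(\Sigma)$. Choose signs so that a twist along $v$ acts by $T_v(\xi)=\xi+\langle\xi,v\rangle v$ and $\langle a_i,a_{i+1}\rangle=1$. Put $r=p-1$. Since
$$
\beta_p=\sigma_1\sigma_2(\sigma_2^{r}\sigma_3\sigma_2^{-r})\sigma_4\cdots\sigma_{n-1},
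$$
we have $\phi=T_{v_1}\circ\cdots\circ T_{v_{n-1}}$, where $v_3=a_3-ra_2$ and $v_i=a_i$ for $i\neq 3$. Therefore
$$
\phi(\xi)-\xi=\sum_i c_iv_i,\qquad c_i=\langle\xi,v_i\rangle+\sum_{j>i}c_j\langle v_j,v_i\rangle.
$$
The $v_i$ form a basis, so a suitable $\xi$ realizes any integer vector $(c_i)$. For this $\xi$,
\begin{equation}\label{e:quad}
\Big\langle\xi,\sum_i c_iv_i\Big\rangle=\sum_i c_i^2+\sum_{i<j}c_ic_j\langle v_i,v_j\rangle.
\end{equation}
The class $[K_1]$ generates the radical of the intersection form on $H_1(\Sigma)$, so
$$
\pm[K_1]=a_1+a_3+\cdots+a_{n-1}=v_1+rv_2+v_3+v_5+\cdots+v_{n-1}.
$$
For these coefficients the first sum in (\ref{e:quad}) is $\frac n2+r^2$. In the second sum only the pairs $(1,2)$, $(1,3)$ and $(2,3)$ contribute, giving $r-r+r$. Thus $|l|=\frac n2+r^2+r$.
\end{proof}

\subsection{Topological isotopy}
A locally flat sphere is {\it simple} if its complement has abelian fundamental group. We need the following two results.

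\begin{itemize}
\item[(T1)] (Lee--Wilczy\'nski \cite{LeW}; Hambleton--Kreck \cite{HK}, Section 4.) Let $M$ be a closed, simply connected topological $4$-manifold with signature $\sigma$. Let $x\in H_2(M)$ be a nonzero class of divisibility $d$, and put
$$
\mu=\max_{0\leq j<d}\big|\sigma-2j(d-j)x^2/d^2\big|.
$$
If $x$ is not characteristic and $b_2(M)\geq\mu$, then $x$ is represented by a simple sphere. If $b_2(M)>\max(\mu,|\sigma|+2)$, then any two simple spheres representing $x$ are ambient isotopic.
\item[(T2)] (Cancellation: \cite{HK}, Theorem B and Section 3; see also \cite{CS}, Theorem 1.1.) Let $W,W_0$ be compact oriented topological $4$-manifolds with finite fundamental group, and suppose that $W_0$ has an $S^2\times S^2$ connected summand. If a homeomorphism $\partial W\to\partial W_0$ extends to a homeomorphism $W\#(S^2\times S^2)\to W_0\#(S^2\times S^2)$, then it extends to a homeomorphism $W\to W_0$.
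\end{itemize}

The uniqueness part of (T1) does not apply to $X_N$, because $b_2=|\sigma|+2$. We get around this by stabilizing once and then cancelling.

\begin{lemma}\label{l:top}
For even $n$, any two simple spheres in $X_N$ representing $A_n$ are topologically ambient isotopic.
\end{lemma}

\begin{proof}
Write $A_n=2B$, so that $B^2=-1$. The lattice $B^\perp$ is unimodular of signature $(1,N-1)$, so it splits off a hyperbolic plane. By Freedman's classification \cite{FQ}, there is a topological decomposition $X_N=M_0\#M_1$ with $H_2(M_0)=B^\perp$ and $H_2(M_1)=\Z B$, in which $M_0$ has an $S^2\times S^2$ summand. (Choose the Kirby--Siebenmann invariant of $M_1$ so that the total vanishes.) For the class $2B$ in $M_1$ we have $b_2=\mu=1$, so (T1) gives a simple sphere $S_0\subset M_1$ in this class. We regard $S_0$ as a sphere in $X_N$. Its exterior $W_0$ has fundamental group $\Z_2$ and has an $S^2\times S^2$ summand.

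Let $S$ be any simple sphere in the class $A_n$, with exterior $W$. In $X_N\#(S^2\times S^2)$ we have $b_2=N+3$ and $\mu=|\sigma|=N-1$. So $S$ and $S_0$ are ambient isotopic there, by (T1). By uniqueness of normal bundles \cite{FQ}, we obtain a homeomorphism $W\#(S^2\times S^2)\to W_0\#(S^2\times S^2)$ whose restriction to the boundary extends over the normal disc bundles. Now (T2) gives a homeomorphism $h:(X_N,S)\to(X_N,S_0)$ that preserves orientations.

The map $h_*$ fixes $B$, so it restricts to an isometry of $H_2(M_0)$. Realize the inverse isometry by a homeomorphism $g$ of $M_0$ that is the identity on a ball \cite{FQ}, and extend $g$ by the identity over $M_1$. Then $g\circ h$ carries $S$ to $S_0$ and acts trivially on homology. By the theorem of Perron and Quinn \cite{Pe,Q}, it is isotopic to the identity.
\end{proof}

\noindent{\bf Proof of Theorem \ref{t:exotic}:}

\vspace{2mm}

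Put $S_p=S_{\beta_p}$. The group $\langle x_1,\dots,x_n\mid\beta_p(x_i)=x_i\rangle$ is the group of the unknot $\hat\beta_p$. So it is infinite cyclic and all the $x_i$ coincide. Since $n$ is even, Lemma \ref{l:pi1} gives (1), and then Lemma \ref{l:top} gives (2).

For a closed, simply connected, oriented $4$-manifold $M$ of simple type with $b_2^+>1$, let $s(M)$ be the absolute value of the sum of all its Seiberg--Witten invariants. This is invariant under orientation-preserving diffeomorphisms, and it doubles under a blow-up. By the link surgery formula, $s(Y_L)$ is the absolute value of the Alexander polynomial of $L$ at $(1,1)$. By Torres' formula, this equals $|\lk(K_1,K_2)|$. Lemmas \ref{l:cover} and \ref{l:link} now give
$$
s(\tilde X_{\beta_p})=4^{N-10}\Big(\frac n2+p(p-1)\Big),
$$
which is strictly increasing in $p\geq 1$. A diffeomorphism of $X_N$ preserves orientation, since the signature is nonzero. If it carried $S_p$ onto $S_{p'}$, it would lift to the double covers. This proves (3). \qed

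\begin{example}
Take $N=10$ and $n=4$, so that the class is
$$
A_4=12H-4E_1-\cdots-4E_9-2E_{10}.
$$
The braids $\sigma_1\sigma_2\sigma_3$ and $\sigma_1\sigma_2^2\sigma_3\sigma_2^{-1}$ give topologically isotopic symplectic spheres in this class. Their double covers have $s=2$ and $s=4$ respectively. The braid $\sigma_1^3\sigma_2^3\sigma_3^3$ gives a third sphere in the same class, whose complement has a nonabelian fundamental group of order $18$.
\end{example}

\section{Constraints from successive blowing-down}

In this section $(X,\omega)$ is a symplectic rational $4$-manifold and $S\subset X$ is a symplectic sphere. We use the following standard facts; see \cite{W,LiW}.
\begin{itemize}
\item Each class in $\E$ is represented by a stable $J$-holomorphic curve of genus zero for every tame $J$, and by an embedded $J$-sphere for generic $J$. The latter also holds for the class $H$ of a standard basis.
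\item For a standard basis, $H-E_i-E_j\in\E$ whenever $i\neq j$. The reflection in $H-E_1-E_2-E_3$ takes a standard basis to a standard basis.
\end{itemize}

\subsection{Exceptional spheres relative to $S$}
Call a tame almost complex structure $J$ {\it adapted} if $S$ is $J$-holomorphic and every other simple $J$-sphere has $c_1\geq 1$. The moduli space of simple spheres has expected dimension $2c_1-2$, which is even. So perturbing $J$ away from $S$ shows that adapted structures exist, and that any two are joined by a path of adapted structures. The first part of the next lemma is a special case of results of McDuff and Opshtein \cite{MO}; we include the short proof.

\begin{lemma}\label{l:exc}
Let $E\in\E$.
\begin{itemize}
\item[(1)] If $E\cdot S\geq 0$, then $E$ is represented by an embedded $J$-sphere for every adapted $J$.
\item[(2)] If $E\cdot S<0$, then $H\cdot E\geq H\cdot S$ for every standard basis with $H\cdot S>0$.
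\end{itemize}
\end{lemma}

\begin{proof}
Let $J$ be adapted, and let $C\neq S$ be a simple $J$-sphere. It can be perturbed to an immersed sphere that is holomorphic for a nearby tame structure. This sphere is automatically regular, because $c_1(C)\geq 1$ (cf. \cite{W}). So $[C]$ is represented by a simple sphere for some generic structure. Positivity of intersections gives $H\cdot C\geq 0$, and also $E\cdot C\geq 0$ unless $[C]=E$.

A stable $J$-curve in the class $E$ gives an expression $E=m[S]+\sum m_i[C_i]$, with $m\geq 0$, $m_i>0$ and simple spheres $C_i\neq S$. Suppose $E\cdot S\geq 0$. Since $E^2=-1$, some $C_i$ has $E\cdot C_i<0$. Then $[C_i]=E$, and $C_i$ is embedded by the adjunction formula. Suppose instead that $E\cdot S<0$. Then $m\geq 1$, and pairing the expression with $H$ gives (2).
\end{proof}

We will blow down classes $E\in\E$ with $E\cdot S\in\{0,1\}$ for as long as possible. The next lemma describes where this process can stop. Its proof is a form of Noether's classical inequality.

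\begin{lemma}\label{l:min}
Suppose that $X=X_N$ with $N\geq 2$, that $S^2=-k\leq -2$, and that no $E\in\E$ has $E\cdot S\in\{0,1\}$. Then $N\geq 10$ and $k\geq 4$. If $k=4$, then $N=10$ and $[S]=A_n$ for some $n\geq 2$ and some standard basis.
\end{lemma}

\begin{proof}
In a standard basis write $[S]=aH-\sum b_iE_i$. First take a basis that is reduced with respect to $\omega$, in the sense of \cite{C1}, Section 4.1. By \cite{C2}, Lemmas 3.3 and 3.4, if $a\leq 0$ in such a basis, then all but one of the $b_i$ lie in $\{0,1\}$. This is excluded by our hypothesis, so $a>0$.

Among all standard bases with $a>0$, choose one with $a$ minimal, ordered so that $b_1\geq b_2\geq\cdots\geq b_N$. Lemma \ref{l:exc}(2) gives $b_i\geq 0$, hence $b_i\geq 2$. The adjunction formula $(a-1)(a-2)=\sum b_i(b_i-1)$ then gives $a\geq 3$. Applying Lemma \ref{l:exc}(2) to $H-E_i-E_j$, we get $a\geq b_i+b_j$ for $i\neq j$. In particular $N\geq 3$, since $S^2<0$.

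The reflection in $H-E_1-E_2-E_3$ replaces $a$ by
$$
2a-b_1-b_2-b_3=(a-b_1-b_2)+(a-b_1-b_3)+b_1>0.
$$
So minimality gives $a\geq b_1+b_2+b_3$.

Put $m=b_3$. From $\sum b_i=3a+k-2$ and $\sum b_i^2=a^2+k$ we obtain
\begin{equation}\label{e:noether}
Q+\sum_{i\geq 3}b_i(m-b_i)=m(k-2)-k,
\end{equation}
where $Q=a(a-3m)-b_1(b_1-m)-b_2(b_2-m)$. At $a=b_1+b_2+m$ we have $Q=2(b_1b_2-m^2)$, and each further unit increase of $a$ raises $Q$ by more than $3m$. Therefore either $a=3m$, $b_1=b_2=m$ and $Q=0$, or else $Q\geq 2m$.

The left side of (\ref{e:noether}) is nonnegative, so $k\geq 3$. Then $\sum b_i>3a\geq 3(b_1+b_2+b_3)$, which forces $N\geq 10$.

Now suppose $k\leq 4$. The right side of (\ref{e:noether}) is at most $2m-4$. Hence $a=3m$ and $b_1=b_2=m$. Each $b_i<m$ contributes at least $m-1$ to the left side, so there is at most one such $b_i$. We also have $\sum b_i=9m+k-2$.

If all the $b_i$ equal $m$, then $m$ divides $k-2$. This gives $m=2$, $k=4$ and $N=10$. Otherwise $2\leq b_N<m$ and $b_N\equiv k-2\pmod m$. This gives $b_N=2$, $k=4$ and $N=10$. In both cases $[S]=A_m$.
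\end{proof}

\noindent{\bf Proof of Theorem \ref{t:sharp}:}

\vspace{2mm}

Let $S,S'$ be homologous and inequivalent. We show that none of (1), (2), (3) holds.

Suppose that some $E\in\E$ has $E\cdot S\in\{0,1\}$. By Lemma \ref{l:exc}(1), $E$ is represented by a symplectic $(-1)$-sphere $C$ that is disjoint from $S$ or meets it once, transversely and positively. There is a sphere $C'$ with the same property for $S'$. Homologous symplectic $(-1)$-spheres are Hamiltonian isotopic, so after moving $S'$ we may assume $C'=C$.

Blow down $C$. As in \cite{C1}, Section 4.2.1, after a small isotopy $S$ and $S'$ descend to symplectic spheres $\bar S,\bar S'$ in a rational manifold $\bar X$. They are homologous, and $\bar S^2=S^2+E\cdot S$. This step is reversible: the pair $(X,S)$ is the connected sum of $(\bar X,\bar S)$ with $\overline{\CP^2}$, taken at a point off $\bar S$ or, pairwise with a line, at a point of $\bar S$. The same holds for $(X,S')$. Hence $\bar S$ and $\bar S'$ are again inequivalent.

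Repeat this until no such class $E$ remains, and keep the notation $\bar X,\bar S,\bar S'$ for the result. Homologous symplectic spheres of square at least $-1$ are isotopic, so $\bar S^2\leq -2$. In particular $\bar X\neq\CP^2$.

Suppose $b_2(\bar X)=2$. For a tame $J$ that makes $\bar S$ holomorphic, $\bar X$ is an $S^2$-bundle over $S^2$ with $J$-holomorphic fibres (cf. \cite{W}). The sphere $\bar S$ is not a fibre, so it has some degree $d\geq 1$ over the base. The adjunction formula reads
$$
-2=(1-1/d)\,\bar S^2-2d,
$$
which forces $d=1$. Thus $\bar S$ is a section, and in the same way $\bar S'$ is a section of some ruling. An $S^2$-bundle over $S^2$ with a section is determined by the square of the section. So $\bar S$ and $\bar S'$ are equivalent, a contradiction.

Hence Lemma \ref{l:min} applies to $(\bar X,\bar S)$. It gives $b_2^-(X)\geq b_2^-(\bar X)\geq 10$ and $S^2\leq\bar S^2\leq -4$, so (1) and (2) fail. If $S^2=-4$, then every sphere that we blew down was disjoint from $S$, and $[\bar S]=A_n$ in a standard basis of $\bar X$. Adding the blown-down classes gives a standard basis of $X$ in which $[S]=A_n$. So (3) fails as well. \qed

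\subsection{Other self-intersections, and plane curves}
Both parts of Corollary \ref{c:more} are detected by the groups $G_\beta$.

\vspace{2mm}

\noindent{\bf Proof of Corollary \ref{c:more}:}

\vspace{2mm}

(1) Start from the surface $X_{N-k+4}$ of Section 2.1. Blow up $k-4$ further points on the proper transform of $F_0$, away from $P$ and $E_{10}$, and let $C_1,\dots,C_{k-4}$ be the new exceptional curves. Choose a K\"ahler form on the resulting $X_N$, and carry out the construction of Section 2.1 for this form with $n=4$. The proper transforms $S'_\beta$ of the spheres $S_\beta$ are homologous symplectic $(-k)$-spheres. Each meets every $C_j$ once, and
$$
\pi_1\Big(X_N\setminus\big(S'_\beta\cup\textstyle\bigcup_jC_j\big)\Big)=G_\beta.
$$

Suppose that $S'_\alpha$ and $S'_\beta$ are symplectically isotopic. Then $\psi(S'_\alpha)=S'_\beta$ for some Hamiltonian diffeomorphism $\psi$. There are structures $J_0,J_1$ adapted to $S'_\beta$ such that the $C_j$ are $J_0$-holomorphic and the $\psi(C_j)$ are $J_1$-holomorphic. Join them by a path $J_t$ of adapted structures.

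By Lemma \ref{l:exc}(1), each class $[C_j]$ has an embedded $J_t$-representative for every $t$. It is unique and automatically regular, so it varies smoothly with $t$. By positivity of intersections, these spheres remain pairwise disjoint and each meets $S'_\beta$ transversely in one point. Thus the configurations $S'_\alpha\cup\bigcup_jC_j$ and $S'_\beta\cup\bigcup_jC_j$ are ambient isotopic, and $G_\alpha\cong G_\beta$. The braids in the proof of Theorem \ref{t:group} therefore give infinitely many symplectic isotopy classes.

(2) The region $P$ misses $E_1,\dots,E_9$, so we may regard it as a subset of $\CP^2$. Choose the constant $c$ so that it also works for the Fubini--Study form. The image $\Gamma_\beta\subset\CP^2$ of $\hat S_\beta$ is then an immersed symplectic sphere of degree $3n$. Outside $P$ it coincides with $n$ members of the pencil. So it has an ordinary $n$-fold point at each base point, one node, and no other singularities.

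At an ordinary $n$-fold point, the local fundamental group of the complement is the product of $\Z$ and a free group of rank $n-1$. Its centre is generated by the meridian of the exceptional curve. By Lemma \ref{l:pi1}, $G_\beta$ is therefore the quotient of $\pi_1(\CP^2\setminus\Gamma_\beta)$ by the nine local centres and the squares of the meridians. This description depends only on the homeomorphism type of the pair $(\CP^2,\Gamma_\beta)$. The claim now follows from the proof of Theorem \ref{t:group}. \qed

\end{document}
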